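\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\lra}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Asymptotic stability of convex shear flows]{Asymptotic stability of convex shear flows at the threshold $\nu^{1/3}$ via relative entropy and vorticity depletion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the 2D Navier-Stokes equations in a finite channel with the Navier-slip boundary condition. We prove that every smooth, strictly convex shear flow with an interior critical point, in particular the plane Poiseuille flow, is asymptotically stable under Sobolev perturbations of size $c\nu^{1/3}$. The solution obeys inviscid damping and enhanced dissipation estimates. This confirms the Navier-slip part of a conjecture of Chen, Li, Shen and Zhang, and requires no symmetry. The main tool is an $L^2$ stability estimate for flows with monotone total vorticity, which needs no smallness of the error.
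\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At high Reynolds number, a laminar flow can be spectrally stable and still be destroyed by a very small disturbance. The transition threshold problem \cite{TTRD,BGM} asks how the admissible size of the disturbance scales with the viscosity $\nu=Re^{-1}$. We study its asymptotic version \cite{MZ}:

\smallskip
{\it Given a norm $\n{\cdot}_X$, find the smallest $\beta$ such that all perturbations with $\n{u^{\rm in}}_X\ll\nu^\beta$ obey inviscid damping and enhanced dissipation estimates.}
\smallskip

Let $\Omega=\T\times I$, where $\T=\R/2\pi\mathbb Z$ and $I=(-1,1)$. We consider shear flows $(U(y),0)$, maintained by the force $(-\nu U'',0)$, with $U$ in the class
\[
\mathrm C:=\big\{U\in C^6[-1,1]:\ m:=\min U''>0,\ \ U'(-1)<0<U'(1)\big\}.
\]
The model case is the plane Poiseuille flow $U=y^2$. Under the Navier-slip condition $u^2=\pa_yu^1=0$ on the walls, the vorticity of the perturbation $u=(u^1,u^2)$ solves
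\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_t\om-\nu\Delta\om+U\pa_x\om-U''\pa_x\phi+u\cdot\nabla\om=0,\\
&\Delta\phi=\om,\quad u=\nabla^\perp\phi=(-\pa_y\phi,\pa_x\phi),\\
&\om|_{y=\pm1}=\phi|_{y=\pm1}=0,\quad \om|_{t=0}=\om^{\rm in}.
\end{aligned}\right.
\end{equation}
The conserved mean of $u^1$ has been removed by a Galilean transformation. For $\om^{\rm in}\in L^2$, this system has a unique global solution, which is classical for $t>0$.

We recall the known bounds in Sobolev spaces. For the Couette flow:
\begin{itemize}
\item $\beta\le\frac13$ in $\T\times\R$ \cite{MZ,WZ1}, and in the channel with Navier-slip BC \cite{WZ2};
\item $\beta\le\frac12$ in the channel with non-slip BC \cite{CLWZ}.
\end{itemize}
A critical point of $U$ slows the enhanced dissipation from $\nu^{1/3}$ to $\nu^{1/2}$. For the Poiseuille flow the known bounds are much weaker:
\begin{itemize}
\item in $\T\times\R$, $\beta\le\frac34+$ \cite{CEW}, then $\frac23+$ \cite{Del}, and recently $\frac58$ \cite{Zh};
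\item in the channel with Navier-slip BC, $\beta\le\frac34$ \cite{DL1}, then $\frac23$ \cite{DL2}, and recently $\frac58$ for the non-zero modes, with an even mean perturbation of size $\nu^{1/6}$ \cite{XC};
\item in the channel with non-slip BC, $\beta\le\frac23$, for all symmetric strictly convex flows \cite{CLSZ}.
\end{itemize}
On the torus, Chen, Jia, Wei and Zhang \cite{CJWZ} used vorticity depletion to reach $\beta\le\frac13$ for the Kolmogorov flow. Chen, Li, Shen and Zhang \cite{CLSZ} conjectured that symmetric convex flows in the channel have $\beta\le\frac12$ with non-slip BC and $\beta\le\frac13$ with Navier-slip BC. The goal of this paper is to prove the latter bound.

\subsection{Main results}
We write $f=\sum_\al f_\al(y)e^{i\al x}$ and $f_{\neq}=f-f_0$. The symbol $\n{\cdot}$ denotes the $L^2$ norm on $\Omega$ or $I$. Implicit constants depend only on $U$.

Our first result compares an arbitrary solution with an approximate solution whose total vorticity is monotone in $y$.

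\begin{theorem}\label{thm:ent}
Let $U\in\mathrm C$. Let $\om^a$ be $C^1$ in $t$ and $C^2$ in $(x,y)$ on $[0,T]\times\overline\Omega$, and vanish on the walls. Set $u^a=\nabla^\perp\Delta^{-1}\om^a$ and
\begin{align*}
R&=\pa_t\om^a-\nu\Delta\om^a+U\pa_x\om^a-U''u^{a,2}+u^a\cdot\nabla\om^a,\\
\sigma(t)&=\n{\pa_x\om^a}_{L^\infty}+\n{\pa_xu^a}_{L^\infty}.
\end{align*}
If $|\pa_y\om^a|\le m/4$ and $|\nabla u^a|\le1$, then every solution of \eqref{NS} satisfies
\begin{equation}\label{ent}
\sup_{[0,T]}\n{\om-\om^a}\lesssim e^{C\int_0^T(\nu+\sigma)dt}\Big(\n{\om^{\rm in}-\om^a(0)}+\int_0^T\n{R}\,dt\Big).
\end{equation}
Moreover, $\nu^{1/2}\n{\nabla\om}_{L^2(0,T;L^2)}\lesssim e^{C\nu T}\n{\om^{\rm in}}$.
\end{theorem}

From it we derive the main theorem.

\begin{theorem}\label{thm:main}
Let $U\in\mathrm C$. There exist $\nu_0,c_0,c>0$ with the following property. Suppose that $0<\nu\le\nu_0$, $\om^{\rm in}\in H^7\cap H^1_0(\Omega)$ and
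\[
\ve:=\n{\om^{\rm in}}_{H^7}\le c_0\nu^{1/3}.
\]
Then the solution of \eqref{NS} satisfies, for all $t\ge0$,
\begin{gather}
\n{\om_0(t)}\lesssim\ve,\qquad \n{\om_{\neq}(t)}\lesssim\ve\big(\lra{\nu t^3}^{-9/8}+\nu^{5/21}\big)e^{-c\nu^{1/2}t},\label{m1}\\
\n{u_{\neq}(t)}\lesssim\ve\big(\lra{t}^{-1}+\nu^{5/21}\big)e^{-c\nu^{1/2}t},\label{m2}\\
\big\Vert e^{c\nu^{1/2}t}\big(|D_x|^{1/2}u_{\neq},\ \nu^{1/6}\om_{\neq},\ \nu^{1/2}\nabla\om_{\neq}\big)\big\Vert_{L^2(0,\infty;L^2)}\lesssim\ve,\label{m3}\\
\n{u_{\neq}(t)}_{L^\infty}\lesssim\ve e^{-c\nu^{1/2}t}.\label{m4}
\end{gather}
More generally, \eqref{m1}--\eqref{m3} hold if $\om^{\rm in}=\om^s+\om^r$ with $\om^s\in H^7\cap H^1_0$, $\om^r\in L^2$ and
\begin{equation}\label{data}
\ve:=\n{\om^s}_{H^7}+\nu^{-5/21}\n{\om^r}\le c_0\nu^{1/3}.
\end{equation}
\end{theorem}

We add some comments.
\begin{itemize}
\item The class $\mathrm C$ contains every $C^6$ profile of the symmetric class of \cite{CLSZ}. Thus the conjectured bound $\beta\le\frac13$ holds, with no symmetry of the flow or of the perturbation.
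\item By \eqref{m1}, all but a fraction $\nu^{5/21}$ of $\om_{\neq}$ decays at a rate governed by the Couette time scale $\nu^{-1/3}$. Accordingly, \eqref{m3} has the weight $\nu^{1/6}$ where the corresponding estimate in \cite{CLSZ} has $\nu^{1/4}$.
\item Taking $\om^s=0$ gives stability for arbitrary $L^2$ vorticity of size $c_0\nu^{4/7}$.
\item We do not prove that $\frac13$ is optimal, and we have not optimized the regularity assumptions. The method does not apply to the non-slip condition, whose boundary layer destroys the monotonicity.
\end{itemize}

\subsection{Key ideas and outline of the proof}
As in \cite{WZ1,CJWZ}, we compare $\om$ with an explicit approximate solution $\om^a$. The obstacle is the reaction term $(u^2-u^{a,2})\pa_y\om^a$ in the equation for the error. Mixing makes $\pa_y\om^a$ grow like $\ve t$ until $t\sim\nu^{-1/3}$. Treating this term as a force therefore costs $\int\n{\pa_y\om^a}_{L^\infty}dt\sim\ve\nu^{-2/3}$. The proof has three ingredients.

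\begin{itemize}
\item {\bf Relative entropy.} The condition $\ve\ll\nu^{1/3}$ is exactly what keeps $U'-\om^a$ increasing in $y$. We measure the error by the vertical displacement $\xi$ between the level sets of $U'-\om$ and of $U'-\om^a$. For the resulting functional the reaction term cancels, and the cost drops to $\int\n{\pa_x\om^a}_{L^\infty}dt\sim\ve\nu^{-1/3}$. For $\om^a=0$ the functional is the finite-amplitude pseudomomentum, see \cite{MS}. Its relative form is modelled on Brenier's derivation of the hydrostatic Euler equations \cite{Br}; the linearized weight appears in \cite{Gr,MW}. The additional point here is that viscosity contributes $-c\nu\n{\nabla\xi}^2$ with no loss involving second derivatives of $\om^a$, which are large.

\item {\bf Vorticity depletion.} We take for $\om^a$ the solution of the linearized Euler equation, multiplied by a damping factor as in \cite{CLWZ,CLSZ} and by a phase that accounts for the mean flow. Vorticity depletion \cite{WZZ,IIJ} makes $\om^a_{\neq}$ small near the critical point, so it decays long before $t=\nu^{-1/2}$. At time $T_*=\nu^{-17/42}$ the solution is within $\ve\nu^{5/21}\le c_0\nu^{4/7}$ of a shear flow. The theorem of Ionescu, Iyer and Jia \cite{IIJ}, recalled in Appendix \ref{app:E}, is the only non-classical result that we use.

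\item {\bf An inviscid interpolation inequality.} After $T_*$ we control the vorticity only in $L^2$. We prove that $L^2$ perturbations of size $\nu^{4/7}$ decay at the rate $\nu^{1/2}$. For this we replace the Orr-Sommerfeld resolvent estimates by one inequality for the Rayleigh operator, uniform over nearby non-symmetric profiles. The mean flow is frozen on intervals of length $O(\nu^{-1/2})$, as in \cite{XC}.
\end{itemize}
Section \ref{sec:R} treats the Rayleigh operator, Section \ref{sec:ent} the relative entropy, Section \ref{sec:app} the approximate solution, and Section \ref{sec:L2} small $L^2$ perturbations. Theorem \ref{thm:main} is proved in Section \ref{sec:main}.

\section{Coercive estimates for the Rayleigh equation}\label{sec:R}

Let $\nabla_\al=(\pa_y,\al)$ and $\Delta_\al=\pa_y^2-\al^2$, inverted with Dirichlet conditions. Let $H^{-1}_\al$ be the dual of $H^1_0(I)$ equipped with the norm $\n{\nabla_\al\cdot}$. For $w\in H^1_0(I)$ and $\psi=\Delta_\al^{-1}w$ we have
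\begin{equation}\label{basic}
\n{w}_{H^{-1}_\al}=\n{\nabla_\al\psi}\le\al^{-2}\n{\nabla_\al w},\qquad \n{w}^2\le\n{\nabla_\al\psi}\n{\nabla_\al w}.
\end{equation}
Fix $r_0>0$ so small that every $V$ in
\[
\mathcal V:=\{V:\n{V-U}_{W^{3,\infty}(I)}\le r_0\}
\]
satisfies $V''\ge m/2$ and $\pm V'(\pm1)\ge\pm U'(\pm1)/2$. The minimum point $y_V$ of $V$ then stays a fixed distance away from the walls.

\begin{proposition}\label{prop:R}
Let $V\in\mathcal V$, $|\al|\ge1$, $\la\in\R$, $w\in H^1_0(I)$ and $\psi=\Delta_\al^{-1}w$. Then $f=(V-\la)w-V''\psi$ satisfies
\begin{equation}\label{R}
\n{\nabla_\al\psi}^2\lesssim\n{\nabla_\al w}\,\n{f}_{H^{-1}_\al}.
\end{equation}
\end{proposition}

For symmetric flows, a viscous counterpart of \eqref{R} is proved in \cite[Section 3]{CLSZ}. We argue by compactness, in the spirit of the limiting absorption principle of \cite{WZZ}.

\begin{proof}
If \eqref{R} fails, there is a sequence of data, whose index we omit, with
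\[
\n{\nabla_\al\psi}=1,\qquad\n{\nabla_\al w}=h^{-2},\qquad\n{f}_{H^{-1}_\al}\le\theta h^2,\qquad 0<\theta\to0.
\]
By \eqref{basic}, $h\le|\al|^{-1}$, $\n{w}\le h^{-1}$ and $\n{w}_{L^\infty}\lesssim h^{-3/2}$. Adding a constant to $V$ and $\la$, we assume $V(y_V)=0$. We extend $V$ to a $C^2$ function on $\R$ with $V''$ constant on each side of $I$. Functions in $H^1_0(I)$ are extended by zero.

{\bf Step 1.} The scales.
We have
\[
\lra{f,w/V''}=\int_I\frac{V-\la}{V''}|w|^2dy+1,
\]
and the left side is $O(\theta)$. Hence $\la\gtrsim h^2$. Also $\la=\n{\la w}_{H^{-1}_\al}=\n{Vw-V''\psi-f}_{H^{-1}_\al}\lesssim1$.

Put $\ell=\la^{1/2}$, let $y_1<y_2$ be the real roots of $V=\la$, and let $d(y)=\min_j|y-y_j|$. By convexity,
\[
|y_j-y_V|\sim\ell,\qquad|V-\la|\sim d(\ell+d),\qquad|V'|\lesssim\ell+d.
\]
Define $\delta=(\theta h^4/\ell)^{1/3}$. Then $\delta=o(h)$, so $\delta=o(\ell)$ and $\al\delta=o(1)$. Moreover,
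\begin{equation}\label{scales}
\delta^{-3/2}\n{f}_{H^{-1}_\al}+\ell\delta^{3/2}\n{w'}\le2(\theta\ell)^{1/2},\qquad\delta^{3/2}\n{w}_{L^\infty}=o(1).
\end{equation}

{\bf Step 2.} We claim that $\psi(y_j)=o(\ell^{1/2})$.
If $y_j$ is within $\delta$ of $\R\setminus I$, then $|\psi(y_j)|\le\delta^{1/2}$. Otherwise, test $f$ against $\eta_j=\delta^{-1}\eta((y-y_j)/\delta)$. Here $\eta\ge0$ is smooth, even, supported in $[-1,1]$, and has integral one. By evenness, $\int(V-\la)\eta_j=O(\delta^2)$. Therefore
\begin{gather*}
|\lra{f,\eta_j}|\lesssim\delta^{-3/2}\n{f}_{H^{-1}_\al},\qquad
\Big|\int(V-\la)w\eta_j\Big|\lesssim\delta^2\n{w}_{L^\infty}+\ell\delta^{3/2}\n{w'},\\
\int V''\psi\eta_j=\psi(y_j)\int V''\eta_j+O(\delta^{1/2}).
\end{gather*}
By \eqref{scales}, $|\psi(y_j)|\lesssim(\theta\ell)^{1/2}+\delta^{1/2}$, as claimed.

{\bf Step 3.} Division by $V-\la$.
Let $\rho$ be smooth, even, supported in $[-1,1]$, equal to one near $0$, and such that $\int\rho=0$. Set
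\[
\rho_j=\rho\Big(\frac{y-y_j}\delta\Big),\qquad\kappa=\frac{1-\rho_1-\rho_2}{V-\la},\qquad\n{\vp}_*=\n{\nabla_\al\vp}+\ell^{-1/2}\max_j|\vp(y_j)|.
\]
Then $|\kappa|\lesssim(\ell\delta)^{-1}$ and $|\kappa'|\lesssim\ell^{-1}(d+\delta)^{-2}$. For $\vp\in H^1_0(I)$ we have $|\vp|\le\max_j|\vp(y_j)|+d^{1/2}\n{\vp'}$, and hence
\[
\n{\nabla_\al(\kappa\vp)}\lesssim\ell^{-1/2}\delta^{-3/2}\n{\vp}_*.
\]
So $|\lra{f,\kappa\vp}|\lesssim\theta^{1/2}\n{\vp}_*$. Since $\int\rho_j=0$, \eqref{scales} also gives
\[
\Big|\int\rho_jw\bar\vp\Big|\lesssim\delta^{3/2}\n{w'}\,\ell^{1/2}\n{\vp}_*+\delta^{3/2}\n{w}_{L^\infty}\n{\vp'}=o(1)\n{\vp}_*.
\]
Now $\kappa f=(1-\rho_1-\rho_2)w-V''\kappa\psi$. We conclude that
\begin{equation}\label{weak}
\int_I\psi'\bar\vp'+\al^2\psi\bar\vp+V''\kappa\psi\bar\vp\,dy=o(1)\n{\vp}_*\qquad\text{for all }\vp\in H^1_0(I).
\end{equation}

{\bf Step 4.} The limit equation.
Write $y=y_V+\ell z$ and
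\[
\Psi(z)=\ell^{-1/2}\psi(y),\quad W(z)=\ell^{-2}V(y),\quad\tilde\kappa(z)=\ell^2\kappa(y),\quad k=|\al|\ell.
\]
Let $z_j$ correspond to $y_j$. Then $\n{\Psi'}^2+k^2\n{\Psi}^2=1$ and $\Psi(z_j)\to0$. Along a subsequence, $\ell$ and $z_j$ converge, the rescaled intervals tend to an interval $I_\infty$, and $W\to W_\infty$ in $C^2_{loc}$. Also $\Psi\to\Psi_\infty$ locally uniformly and weakly in $H^1_{loc}$. The limit vanishes outside $I_\infty$ and at the two roots of $W_\infty=1$, and $\Psi_\infty'\in L^2(\R)$.

Near $z_j$, the function $\tilde\kappa$ equals $O(1)$ plus an odd function of $z-z_j$ of size $O(|z-z_j|^{-1})$. For small $r$ it follows that
\[
\Big|\int_{|z-z_j|<r}\tilde\kappa G\,dz\Big|\lesssim r^{1/2}\n{G}_{C^{1/2}},
\]
uniformly along the sequence. We may therefore pass to the limit in the last term of \eqref{weak} on bounded sets of $z$.

First take $\vp=\psi$. By Step 2, $\n{\psi}_*=1+o(1)$. Since $\tilde\kappa>0$ outside a fixed interval $[-Z,Z]$, we get
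\[
\int_{-Z}^Z\frac{W_\infty''|\Psi_\infty|^2}{W_\infty-1}dz\le-1.
\]
Thus $\Psi_\infty\not\equiv0$. As $k\n{\Psi}\le1$, we may assume that $k$ converges to a finite limit. Next take fixed test functions of $z$ in \eqref{weak}. Dropping the subscript $\infty$ from $\Psi$ and $W$, we obtain
\begin{equation}\label{lim}
\Psi''=\Big(k^2+\frac{W''}{W-1}\Big)\Psi\quad\text{in }I_\infty.
\end{equation}
The right side is in $L^2_{loc}$ by Hardy's inequality, so $\Psi\in C^1(I_\infty)$.

On a bounded component $J$ of $I_\infty\setminus\{z_1,z_2\}$ we have $\Psi\in H^1_0(J)$. Testing \eqref{lim} with $\Psi$ and integrating by parts gives
\begin{equation}\label{sq}
\int_J\Big|\Psi'-\frac{W'}{W-1}\Psi\Big|^2+k^2|\Psi|^2dz=0.
\end{equation}
If $\lim\ell>0$, then $I_\infty$ is bounded and $k>0$, so $\Psi\equiv0$.

If $\lim\ell=0$, then $I_\infty=\R$. On each of the two outer half-lines, $|\Psi|$ is convex by \eqref{lim}, vanishes at the endpoint, and is $O(|z|^{1/2})$. So it vanishes there. On $(z_1,z_2)$, \eqref{sq} shows that $\Psi$ is a multiple of $W-1$, and $\Psi'(z_2)=0$ forces $\Psi\equiv0$. Both cases contradict $\Psi\not\equiv0$.
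\end{proof}

We now convert \eqref{R} into a space-time estimate. For a time interval $J$, put
\[
\N_J(w)=\n{w}_{L^\infty(J;L^2)}+\nu^{1/2}\n{\nabla w}_{L^2(J;L^2)}.
\]

\begin{lemma}\label{lem:ST}
Let $V\in\mathcal V$ and $J=[t_0,t_1]$. Let $w\in L^2(J;H^1_0(\Omega))$ have zero mean in $x$, and let $u=\nabla^\perp\Delta^{-1}w$. Suppose that $f=\pa_tw+V\pa_xw-V''u^2\in L^2(J;H^{-1})$. Then, for $s=0,1$,
\[
\n{|D_x|^{s/2}u}^2_{L^2(J;L^2)}\lesssim\N_J(w)\Big(\N_J(w)+\nu^{-1/2}\n{|D_x|^{s-1}f}_{L^2(J;H^{-1})}\Big).
\]
\end{lemma}

\begin{proof}
Extend each mode $w_\al$ continuously to $t\in\R$ by solving
\[
\pa_tw_\al+i\al(V-V''\Delta_\al^{-1})w_\al=\pm\nu(\Delta_\al-M)w_\al,\qquad w_\al(\pm1)=0.
\]
We take the sign $+$ for $t>t_1$ and the sign $-$ for $t<t_0$. The right side defines the extension of $f_\al$. Test with $w_\al/V''$ and take the real part, so that the term containing $i\al$ drops out. For a large fixed $M$ we obtain
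\[
\nu^{1/2}\n{\nabla_\al w_\al}_{L^2(\R\setminus J;L^2)}+\nu^{-1/2}\n{f_\al}_{L^2(\R\setminus J;H^{-1}_\al)}\lesssim e_\al:=\n{w_\al(t_0)}+\n{w_\al(t_1)}.
\]
Now take the Fourier transform in $t$ and apply \eqref{R} at each frequency. By Plancherel's theorem,
\[
|\al|\n{u_\al}^2_{L^2(\R;L^2)}\lesssim\big(e_\al+\nu^{1/2}\n{\nabla_\al w_\al}_{L^2(J;L^2)}\big)\big(e_\al+\nu^{-1/2}\n{f_\al}_{L^2(J;H^{-1}_\al)}\big).
\]
Multiply by $|\al|^{s-1}$ and sum over $\al\ne0$.
\end{proof}

\section{Relative entropy estimates}\label{sec:ent}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:ent}}]
We compute for $t>0$, where $\om$ is classical. The initial time is reached by continuity in $L^2$. We display only the vertical argument of each function.

{\bf Step 1.} The functional.
Extend $U$ to a $C^2$ function on $\R$ with $U''$ constant on each side of $I$. Extend $\om^a$ and $R$ by zero. Let $\Pi$ be the projection of $\R$ onto $[-1,1]$. Put
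\[
v=(U,0)+u,\qquad v^a=\big((U,0)+u^a\big)\circ\Pi,\qquad q=U'-\om,\qquad q^a=U'-\om^a.
\]
Then $b:=\pa_yq^a$ satisfies $3m/4\le b\le C$ on $\T\times\R$. The equations read
\begin{equation}\label{q}
(\pa_t+v\cdot\nabla)q=-\nu\Delta\om,\qquad(\pa_t+v^a\cdot\nabla)q^a=-1_I(\nu\Delta\om^a+R).
\end{equation}
The second one holds outside $I$ too, because $v^{a,2}=0$ there.

For $(x,y)\in\Omega$, define $p=p(t,x,y)\in\R$ and $\xi$ by
\[
q^a(t,x,p)=q(t,x,y),\qquad\xi=p-y.
\]
The function $\xi$ is Lipschitz in $(x,y)$, vanishes on the walls, and satisfies $|\xi|\sim|\om-\om^a|$. The relative entropy is
\[
\mathcal H=\int_\Omega\Theta,\qquad\Theta=\int_y^p\big(q(y)-q^a(y')\big)dy'.
\]
The bounds on $b$ give $\mathcal H\sim\n{\xi}^2\sim\n{\om-\om^a}^2$.

{\bf Step 2.} The transport terms.
The integrand of $\Theta$ vanishes at $y'=p$, so derivatives of $p$ do not appear when we differentiate $\Theta$. Using $q(y)-q^a(y)=\int_y^pb\,dy'$, we find
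\[
(\pa_t+v\cdot\nabla)\Theta=\xi\,(\pa_t+v\cdot\nabla)q-\int_y^p\big(\pa_tq^a(y')+v(y)\cdot\nabla q^a(y')\big)dy'.
\]
Insert \eqref{q} and integrate over $\Omega$. Since $v$ is divergence free and tangent to the walls,
\begin{equation}\label{dH}
\frac{d\mathcal H}{dt}=\nu\mathcal D+\int_\Omega\int_y^pR\,dy'-\int_\Omega\int_y^p\big(v(y)-v^a(y')\big)\cdot\nabla q^a(y')\,dy',
\end{equation}
where
\[
\mathcal D=\int_\Omega\Big(-\xi\Delta\om+\int_y^p1_I\Delta\om^a\,dy'\Big).
\]
We have $|\int_y^pR\,dy'|\le|\xi|\,\mathcal MR$, where $\mathcal M$ is the uncentered Hardy-Littlewood maximal function in $y$. So the second term in \eqref{dH} is $O(\n{R}\n{\xi})$.

In the third term, put $\om^e=\om-\om^a$ and $u^e=u-u^a=\nabla^\perp\phi^e$. Then
\[
v(y)-v^a(y')=u^e(y)+\big(v^a(y)-v^a(y')\big).
\]
The component $u^{e,2}$, which carries the reaction term, contributes
\[
-\int_\Omega u^{e,2}\int_y^pb\,dy'=\int_\Omega u^{e,2}\om^e=\int_\Omega\pa_x\phi^e\Delta\phi^e=0.
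\]
For the rest we use $|\pa_xq^a|\le\sigma$, $|\pa_yv^{a,1}|\lesssim1$ and $|\pa_yv^{a,2}|=|\pa_xv^{a,1}|\le\sigma$. The remaining contributions are then bounded by
\[
C\sigma\int_\Omega\big(|u^{e,1}||\xi|+\xi^2\big)\lesssim\sigma\n{\xi}^2.
\]

{\bf Step 3.} The viscous term.
Differentiating $\om=U'(y)-q^a(p)$ gives, almost everywhere,
\[
\om_x=\om^a_x(p)-b(p)\xi_x,\qquad\om_y=U''(y)-b(p)(1+\xi_y).
\]
On the set $\{|p|=1\}$ we have $\nabla p=0$ a.e., and we give $b(p)$ its value from inside $I$.

Since $\om^a_x$ vanishes on the walls,
\[
\pa_x\int_y^p\om_x^a\,dy'=\int_y^p1_I\om^a_{xx}\,dy'+\om^a_x(p)\xi_x.
\]
So the $x$-derivatives contribute to $\mathcal D$ exactly
\[
\int_\Omega\big(\xi_x\om_x-\om^a_x(p)\xi_x\big)=-\int_\Omega b(p)\xi_x^2.
\]

For the $y$-derivatives, let $\gamma=\om^a_y\circ\Pi$, so that $\int_y^p1_I\om^a_{yy}\,dy'=\gamma(p)-\gamma(y)$. Because $p(\pm1)=\pm1$, we have $\int_I\gamma(y)dy=\int_I\gamma(p)(1+\xi_y)dy$. Also $b(p)+\gamma(p)=U''(p)+1_{|p|>1}\gamma(p)$. Hence the $y$-derivatives contribute
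\[
\int_\Omega\xi_y\big(\om_y-\gamma(p)\big)=-\int_\Omega b(p)\xi_y^2+\int_\Omega\big(U''(y)-U''(p)\big)\xi_y-\int_{\{|p|>1\}}\gamma(p)\xi_y.
\]
To bound the last integral, fix $x$ and let $S=\{y:p>1\}$. On $S$, $\gamma(p)$ is a constant of modulus at most $m/4$. Furthermore $\int_Sp_y\,dy=\int_I\pa_y(p-1)_+dy=0$. Thus
\[
\Big|\int_S\xi_y\,dy\Big|=|S|\le\int_S(p_y-1)^2dy=\int_S\xi_y^2\,dy.
\]
The set $\{p<-1\}$ is handled in the same way. As $U''$ is Lipschitz, we conclude that
\[
\mathcal D\le-\frac m2\n{\nabla\xi}^2+C\n{\xi}\n{\xi_y}\le-\frac m4\n{\nabla\xi}^2+C\n{\xi}^2.
\]

Collecting the estimates, we obtain
\[
\frac{d\mathcal H}{dt}+\frac{m\nu}4\n{\nabla\xi}^2\le C(\nu+\sigma)\mathcal H+C\n{R}\mathcal H^{1/2}.
\]
Gronwall's inequality gives \eqref{ent}. For the last assertion, take $\om^a=0$. Then $\sigma=0$, $R=0$ and $|\nabla\om|\lesssim|\nabla\xi|+|\xi|$.
\end{proof}

\section{Construction of the approximate solution}\label{sec:app}

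Assume \eqref{data} with $c_0\le1$. Let $\ve_\al=\n{\om^s_\al e^{i\al x}}_{H^4}$, so that
\begin{equation}\label{sum}
\sum_{\al\ne0}\al^2\ve_\al\lesssim\ve.
\end{equation}
Let $\bar\om=\om^s_0$ and let $(\bar u,0)$ be its velocity. Then $\n{\bar u}_{C^3}\lesssim\ve$. For $\al\neq0$, let $(\om^L_\al,\phi^L_\al)$ solve the linearized Euler equation \eqref{euler} with datum $\om^s_\al$. It vanishes on the walls for all time. We define
\[
\om^a=\bar\om+\sum_{\al\ne0}g_\al\,\om^L_\al e^{i\al x},\qquad g_\al=\exp\Big(-\frac13\nu\al^2(U')^2t^3-i\al t\bar u\Big).
\]
Then $\om^a$ is real, vanishes on the walls, and $\om^a(0)=\om^s$. We use it for $t\le T_*$, where
\[
T_*=\nu^{-\frac13-\frac1{14}},\qquad\tau=\nu^{1/3}t,\qquad\La=\max\{1,\tau\}.
\]
On $[0,T_*]$ we have
\begin{equation}\label{La}
\La\le\nu^{-1/14},\qquad\La^{9/2}\le\lra t.
\end{equation}

\begin{proposition}\label{prop:app}
Let $R$ and $\sigma$ be as in Theorem \ref{thm:ent}. For $0\le t\le T_*$,
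\begin{gather}
\n{\pa_y\om^a}_{L^\infty}\lesssim\ve\nu^{-1/3},\qquad\n{\nabla u^a}_{L^\infty}\lesssim\ve,\qquad\sigma+\n{u^a_{\neq}}_{L^\infty}\lesssim\ve\La^{-21/8},\label{a1}\\
\n{\om^a_{\neq}}\lesssim\ve\La^{-27/8},\qquad\n{|D_x|^{1/2}u^a_{\neq}}\lesssim\ve\lra t^{-1},\label{a2}\\
\int_0^{T_*}\n{R}\,dt\lesssim\ve\nu^{5/21}.\label{a3}
\end{gather}
\end{proposition}

\begin{proof}
We estimate one mode at a time and sum by \eqref{sum}. The index $\al$ is dropped from $g$, $\om^L$ and $\phi^L$.

{\bf Step 1.} The damping factor.
Let $\Gamma=\exp(-\La^3(U')^2/6)$. Since $|U'|\sim|y-y_*|$, where $y_*$ is the critical point of $U$,
\[
\n{|U'|^j\Gamma}_{L^r}\lesssim\La^{-\frac32(j+\frac1r)}.
\]
We have $|g|^{1/2}\lesssim\Gamma$, $\ve t\le\tau$ and $\al^2\tau^3|U'||g|^{1/4}\lesssim|\al|\tau^{3/2}$. Hence
\begin{equation}\label{g}
|g|\lesssim\Gamma,\qquad|g'|\lesssim|\al|\tau\La^{1/2}\Gamma,\qquad|g''|\lesssim\al^2\tau\La^2\Gamma.
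\end{equation}
By the depletion estimate \eqref{dep} and by \eqref{La},
\begin{equation}\label{Gw}
\n{|U'|^j\Gamma\om^L(t)}_{L^r}\lesssim\ve_\al\La^{-\frac{21}8-\frac32(j+\frac1r)}.
\end{equation}
Together with \eqref{A0}, this proves the last two bounds in \eqref{a1} and the first bound in \eqref{a2}.

{\bf Step 2.} The profile.
Let $F=e^{i\al tU}\om^L$ and $\vp=U''\phi^L$. Then
\begin{align*}
F&=\om^s_\al+i\al\int_0^te^{i\al sU}\vp\,ds,\\
F'&=(\om^s_\al)'+i\al\int_0^te^{i\al sU}(\vp'+i\al sU'\vp)\,ds,\\
F''&=(\om^s_\al)''+i\al\int_0^te^{i\al sU}\big(\vp''+2i\al sU'\vp'+i\al sU''\vp-\al^2s^2(U')^2\vp\big)ds.
\end{align*}
By \eqref{damp}, $\n{\al\vp}\lesssim\ve_\al\lra s^{-2}$ and $\n{\vp'}\lesssim\ve_\al\lra s^{-1}$. By \eqref{dep}, $\n{\vp''}\lesssim\ve_\al$. Interpolation gives $\n{\vp}_{L^\infty}\lesssim\ve_\al\lra s^{-3/2}$ and $\n{\vp'}_{L^\infty}\lesssim\ve_\al\lra s^{-1/2}$. Thus
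\begin{equation}\label{F1}
\n{F'}\lesssim|\al|\ve_\al\log(2+t),\qquad\n{F'}_{L^\infty}\lesssim\al^2\ve_\al\lra t^{1/2}.
\end{equation}
Next, take $\Gamma$ and $\La$ at time $t$. The relation $(\phi^L)''=\om^L+\al^2\phi^L$ and \eqref{damp}--\eqref{dep} show that
\[
\n{\Gamma\vp''(s)}\lesssim|\al|\ve_\al\big(\La^{-3/2}+\lra s^{-7/8}\big).
\]
The other three terms in the integrand of $F''$ obey the same bound after multiplication by $\Gamma$, because $|U'|\Gamma\lesssim\La^{-3/2}$ and $|U'|^2\Gamma\lesssim\La^{-3}$. Using \eqref{La}, we get
\begin{equation}\label{F2}
\n{\Gamma F''}\lesssim\al^2\ve_\al\lra t\La^{-3/2}.
\end{equation}

The same formulas and \eqref{A0} bound $\om^a_\al e^{i\al x}$ in $C^1_t\cap C^2_{x,y}$ by $C(T_*)\al^2\ve_\al$. So $\om^a$ has the regularity required in Theorem \ref{thm:ent}. Since
\[
\pa_y\om^a_\al=e^{-i\al tU}(-i\al tU'gF+g'F+gF'),
\]
the estimates \eqref{g}--\eqref{F1} yield
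\begin{equation}\label{Lip}
\n{\pa_y\om^a}_{L^\infty}\lesssim\ve\big(t\La^{-33/8}+\lra t^{1/2}\big)\lesssim\ve\nu^{-1/3}.
\end{equation}
This completes the proof of \eqref{a1}.

{\bf Step 3.} The stream function.
Write $\phi^a_\al=\Delta_\al^{-1}(g\om^L)=g\phi^L+\chi$. Then $\chi(\pm1)=0$ and
\[
\Delta_\al\chi=-2(g'\phi^L)'+g''\phi^L.
\]
Test this with $\chi$ and use $\n{\chi}_{L^\infty}\lesssim\n{\chi'}$. By \eqref{g} and \eqref{damp},
\begin{equation}\label{chi}
\n{\nabla_\al\chi}\lesssim\big(\n{g'}_{L^\infty}+\n{g''}\big)\n{\phi^L}\lesssim|\al|\ve_\al\,\tau\La^{5/4}\lra t^{-2}.
\end{equation}
It follows from this and \eqref{La} that
\begin{equation}\label{ua}
\n{u^{a,2}_\al}\lesssim|\al|\ve_\al\La^{9/4}\lra t^{-2},\qquad\n{u^a_\al}\lesssim|\al|\ve_\al\lra t^{-1}.
\end{equation}
This completes the proof of \eqref{a2}.

{\bf Step 4.} The residual.
Put $H=gF$. Since $\pa_tg=-(\nu\al^2t^2(U')^2+i\al\bar u)g$, both $\bar u\,\pa_x\om^a$ and the leading viscous term cancel. What remains is
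\begin{gather*}
R=-\nu\bar\om''+u^a_{\neq}\cdot\nabla\om^a+\sum_{\al\ne0}\big(-i\al U''\chi+\nu e^{-i\al tU}Q\big)e^{i\al x},\\
Q=\al^2H+i\al tU''H+2i\al tU'H'-H''.
\end{gather*}
The first term contributes $O(\nu T_*\ve)=O(\nu^{25/42}\ve)$ to \eqref{a3}. For the second, \eqref{a1}, \eqref{Lip}, \eqref{ua} and \eqref{La} give
\[
\n{u^a_{\neq}\cdot\nabla\om^a}\lesssim\ve^2\big(\lra t^{-1}+\La^{9/4}\lra t^{-3/2}\big)\lesssim\ve^2\lra t^{-1}.
\]
Its contribution is $O(\ve\nu^{1/3}|\log\nu|)$. By \eqref{chi},
\[
\int_0^{T_*}\n{\al\chi}\,dt\lesssim|\al|\ve_\al\,\nu^{1/3}\big(|\log\nu|+\nu^{-5/56}\big)\lesssim|\al|\ve_\al\,\nu^{41/168}.
\]
Finally, \eqref{g}--\eqref{F2} give
\begin{gather*}
\n{\al^2H}+\n{\al tH}+\n{\al tU'g'F}+\n{gF''}\lesssim\al^2\ve_\al\lra t\La^{-3/2},\\
\n{\al tU'gF'}\lesssim\al^2\ve_\al\,t\La^{-3/2}\log(2+t),\qquad
\n{g''F}+\n{g'F'}\lesssim\al^2\ve_\al\La^{3/2}\log(2+t).
\end{gather*}
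As $\La^3\le\lra t$, we obtain
\[
\nu\int_0^{T_*}\n{Q}\,dt\lesssim\al^2\ve_\al\,\nu|\log\nu|\int_0^{T_*}\lra t\La^{-3/2}dt\lesssim\al^2\ve_\al\,\nu^{25/84}|\log\nu|.
\]
Each of the exponents $\frac{25}{42},\frac13,\frac{41}{168},\frac{25}{84}$ exceeds $\frac5{21}=\frac{40}{168}$. This proves \eqref{a3}.
\end{proof}

\section{Inviscid damping and enhanced dissipation for $L^2$ perturbations}\label{sec:L2}

In this section the mean flow is compared with a fixed profile $V\in\mathcal V$ such that $\int_IV=\int_IU$. For a solution of \eqref{NS}, we set
\[
\tilde u=U+u^1_0-V,\qquad\zeta=-\pa_y\tilde u.
\]
Since $\int_I\tilde u=0$, we have $\n{\tilde u}_{H^1}\lesssim\n{\zeta}$.

\begin{proposition}\label{prop:L2}
There exist $K\ge1$ and $c_1>0$ such that the following holds for small $\nu$. Let $J=[t_0,t_1]$ with $|J|\le K\nu^{-1/2}$, and suppose that
\begin{equation}\label{small}
\N_J(\zeta)+\N_J(\om_{\neq})\le c_1\nu^{4/7}.
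\end{equation}
Then
\begin{equation}\label{win}
\N_J(\om_{\neq})+\big\Vert\big(\nu^{1/14}|D_x|^{1/2}u_{\neq},\ \nu^{1/4}\om_{\neq},\ \nu^{-1/2}(u^2\om)_0\big)\big\Vert_{L^2(J;L^2)}\lesssim\n{\om_{\neq}(t_0)}.
\end{equation}
If $|J|=K\nu^{-1/2}$, then $\n{\om_{\neq}(t_1)}\le\frac12\n{\om_{\neq}(t_0)}$.
\end{proposition}

\begin{proof}
The implicit constants below do not depend on $K$ or on $c_1\le1$. We abbreviate
\[
\N=\N_J(\om_{\neq}),\qquad A(t)=\n{|D_x|^{1/2}u_{\neq}},\qquad a=\n{A}_{L^2(J)},\qquad\mu=c_1\nu^{1/14},
\]
and $w=\zeta+\om_{\neq}$. By \eqref{small}, $\nu^{-1/2}(\N_J(\zeta)+\N)\le\mu$. The non-zero modes satisfy
\begin{equation}\label{neq}
f:=\pa_t\om_{\neq}+V\pa_x\om_{\neq}-V''u^2=\nu\Delta\om_{\neq}-\tilde u\,\pa_x\om_{\neq}-\nabla\cdot(u_{\neq}w)_{\neq}.
\end{equation}
Multiplication by $\tilde u$ is bounded on $H^1_0(I)$ for the norm $\n{\nabla_\al\cdot}$, with bound $C\n{\zeta}$. By duality, the same is true on $H^{-1}_\al$.

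{\bf Step 1.} Estimate for $a$.
By \eqref{basic} and \eqref{A1},
\[
\n{f-\nu\Delta\om_{\neq}}_{H^{-1}}\lesssim\n{w}\big(\n{\pa_xu_{\neq}}+\n{u_{\neq}}_{L^\infty}\big)\lesssim\n{w}A^{2/3}\n{\nabla\om_{\neq}}^{1/3}.
\]
Lemma \ref{lem:ST} with $s=1$ and H\"older's inequality in time give
\[
a^2\lesssim\N^2+\mu\nu^{-1/6}a^{2/3}\N^{4/3}.
\]
Since $(\mu\nu^{-1/6})^{3/4}\le\nu^{-1/14}$, it follows that
\begin{equation}\label{a}
a\lesssim\nu^{-1/14}\N,\qquad\mu a\lesssim c_1\N.
\end{equation}

{\bf Step 2.} Estimates without loss.
We now give up half a derivative in $x$. By \eqref{A2} and $\sum_{\al\neq0}\al^{-2}<\infty$,
\[
\n{|D_x|^{-1}(f-\nu\Delta\om_{\neq})}_{H^{-1}}\lesssim\n{\zeta}\n{u_{\neq}}+\n{u^1_{\neq}w}_{H^{-1}}+\sup_\al\n{(u^2w)_\al}\lesssim\n{w}A.
\]
Lemma \ref{lem:ST} with $s=0$ and \eqref{a} yield
\[
\n{u_{\neq}}^2_{L^2(J;L^2)}\lesssim\N(\N+\mu a)\lesssim\N^2.
\]
Using \eqref{basic} for the first bound and \eqref{A2} for the second, we deduce
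\begin{equation}\label{ED}
\n{\om_{\neq}}^2_{L^2(J;L^2)}\lesssim\nu^{-1/2}\N^2,\qquad\nu^{-1/2}\n{(u^2\om)_0}_{L^2(J;L^2)}\lesssim\mu a\lesssim\N.
\end{equation}

{\bf Step 3.} Energy estimate.
Test \eqref{neq} with $\om_{\neq}/V''$. The terms containing $V\pa_x$, $\tilde u\pa_x$ and $V''u^2$ vanish. By \eqref{A2} and Ladyzhenskaya's inequality,
\begin{align*}
\frac d{dt}\int_\Omega\frac{\om_{\neq}^2}{V''}+c\nu\n{\nabla\om_{\neq}}^2&\lesssim\nu\n{\om_{\neq}}^2+\int_I|\pa_y\zeta||(u^2\om_{\neq})_0|\,dy+\int_\Omega|u^2|\,\om_{\neq}^2\\
&\lesssim\nu\n{\om_{\neq}}^2+A\n{\om_{\neq}}\big(\n{\pa_y\zeta}+\n{\nabla\om_{\neq}}\big).
\end{align*}
The integral of the right side over $J$ is $O(K\nu^{1/2}\N^2+\mu a\N)$. So, for $t_0\le s\le t\le t_1$,
\begin{equation}\label{en}
\n{\om_{\neq}(t)}^2+\nu\int_s^t\n{\nabla\om_{\neq}}^2\lesssim\n{\om_{\neq}(s)}^2+(K\nu^{1/2}+c_1)\N^2.
\end{equation}
If $K\nu^{1/2}+c_1$ is small, this gives $\N\lesssim\n{\om_{\neq}(t_0)}$. Then \eqref{win} follows from \eqref{a} and \eqref{ED}.

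If $|J|=K\nu^{-1/2}$, take $t=t_1$ in \eqref{en} and average over $s\in J$. By \eqref{ED},
\[
\n{\om_{\neq}(t_1)}^2\lesssim(K^{-1}+K\nu^{1/2}+c_1)\n{\om_{\neq}(t_0)}^2.
\]
It remains to choose $K$ large, and then $c_1$ and $\nu$ small.
\end{proof}

\section{Asymptotic stability of the convex flow}\label{sec:main}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Assume \eqref{data} with $\ve>0$, and put
\[
E=\ve\nu^{5/21}\le c_0\nu^{4/7}.
\]

{\bf Step 1.} The interval $[0,T_*]$.
If $c_0$ is small, \eqref{a1} shows that $\om^a$ satisfies the hypotheses of Theorem \ref{thm:ent}. It also gives
\[
\int_0^{T_*}(\nu+\sigma)dt\lesssim\nu T_*+\ve\nu^{-1/3}\lesssim1.
\]
Since $\n{\om^{\rm in}-\om^a(0)}=\n{\om^r}\le E$, Theorem \ref{thm:ent} and \eqref{a3} yield
\begin{equation}\label{ph1}
\sup_{[0,T_*]}\n{\om-\om^a}\lesssim E,\qquad\nu^{1/2}\n{\nabla\om}_{L^2(0,T_*;L^2)}\lesssim\ve.
\end{equation}
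By \eqref{a2}, $\n{\om^a_{\neq}(T_*)}\lesssim\ve\nu^{27/112}$, and $\frac{27}{112}>\frac5{21}$. Therefore
\begin{equation}\label{T*}
\n{\om_0(T_*)-\bar\om}+\n{\om_{\neq}(T_*)}\le C_1E.
\end{equation}

{\bf Step 2.} The interval $[T_*,\infty)$.
Let $\om^h(t)=e^{\nu(t-T_*)\pa_y^2}\bar\om$ be the Dirichlet heat flow, with velocity $(u^h,0)$. Since $\bar\om\in H^2\cap H^1_0$, the operator $\pa_y^2$ commutes with this flow. The maximum principle then gives $\n{\om^h(t)}_{W^{2,\infty}}\lesssim\ve$. The remainder $w_0=\om_0-\om^h$ solves
\[
\pa_tw_0-\nu\pa_y^2w_0=-\pa_y(u^2\om)_0,\qquad w_0(t,\pm1)=0.
\]
Hence, for every $T>T_*$,
\begin{equation}\label{mean}
\N_{[T_*,T]}(w_0)\lesssim\n{w_0(T_*)}+\nu^{-1/2}\n{(u^2\om)_0}_{L^2(T_*,T;L^2)}.
\end{equation}

Let $t_n=T_*+nK\nu^{-1/2}$ and $J_n=[t_n,t_{n+1}]$. On $J_n$ we use the profile $V=U+u^h(t_n)$, which lies in $\mathcal V$ for small $\nu$. The corresponding function $\zeta$ is $w_0+\om^h-\om^h(t_n)$. Because $\frac14>\frac5{21}$, for small $\nu$ we have
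\[
\N_{J_n}\big(\om^h-\om^h(t_n)\big)\le C(K\nu^{1/2}+K^{1/2}\nu^{1/4})\ve\le E.
\]

Let $C_2\ge C_1$ be a constant to be fixed, and suppose that for some $T>T_*$
\begin{equation}\label{boot}
\N_{[T_*,T]}(w_0)+\N_{[T_*,T]}(\om_{\neq})\le2C_2E.
\end{equation}
By \eqref{T*}, this holds for $T$ close to $T_*$. If $(2C_2+1)c_0\le c_1$, then \eqref{small} holds on each $J_n\cap[T_*,T]$. Proposition \ref{prop:L2} gives
\begin{equation}\label{geo}
\n{\om_{\neq}(t_n)}\le2^{-n}C_1E\qquad\text{whenever }t_n\le T.
\end{equation}
Summing \eqref{win} over $n$ and using \eqref{mean}, we bound the left side of \eqref{boot} by $CC_1E$. Here $C\geq1$ does not depend on $C_2$. We fix $C_2=CC_1$ and then choose $c_0$. By continuity, \eqref{boot} and \eqref{geo} hold for all $T$, and \eqref{win} holds on every $J_n$.

{\bf Step 3.} The decay estimates.
Take $c=(\log2)/(2K)$. Note that $\nu^{1/2}T_*\le1$. The bounds \eqref{m1} and \eqref{m2} follow from \eqref{a2} and \eqref{ph1} for $t\le T_*$. For $t\ge T_*$ they follow from \eqref{win}, \eqref{boot} and \eqref{geo}.

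We turn to \eqref{m3}. On $[0,T_*]$, the contribution of $\om^a$ to the first two components is $O(\ve)$ by \eqref{a2}. That of $\om-\om^a$ is $O(T_*^{1/2}E)=O(\nu^{1/28}\ve)$. The third component is bounded in \eqref{ph1}. On $[T_*,\infty)$, \eqref{win} and \eqref{geo} bound the three components by $C\nu^{-1/14}E$, $C\nu^{-1/12}E$ and $CE$, each of which is $O(\ve)$.

Finally, let $\om^r=0$. Testing \eqref{NS} with $\om^3$ gives
\[
\frac d{dt}\n{\om}_{L^4}\lesssim\n{u^2}_{L^4}\lesssim\n{\om_{\neq}}.
\]
By \eqref{m1}, $\n{\om(t)}_{L^4}\lesssim\ve\nu^{-1/3}$. Let $\om^e=(\om-\om^a)_{\neq}$ for $t\le T_*$, and $\om^e=\om_{\neq}$ for $t>T_*$. Elliptic regularity and interpolation give
\[
\n{\nabla\Delta^{-1}\om^e}_{L^\infty}\lesssim\n{\om^e}_{L^{12/5}}\le\n{\om^e}^{2/3}\n{\om^e}_{L^4}^{1/3}\lesssim\ve\,\nu^{\frac{10}{63}-\frac19}e^{-\frac23c\nu^{1/2}t}.
\]
Since $\frac{10}{63}>\frac19$, this and \eqref{a1} prove \eqref{m4}, after decreasing $c$.
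\end{proof}

\appendix
\section{Sobolev estimates}

\begin{lemma}
If $|\al|\ge1$ and $\psi=\Delta_\al^{-1}w$, then
\begin{equation}\label{A0}
\al^2\n{\psi}_{L^\infty}+|\al|\n{\psi'}_{L^\infty}+\n{\psi''}_{L^\infty}\lesssim\n{w}_{L^\infty}.
\end{equation}
Let $\om\in H^1_0(\Omega)$ have zero mean in $x$. Put $u=\nabla^\perp\Delta^{-1}\om$, $A=\n{|D_x|^{1/2}u}$ and $B=\n{\nabla\om}$. Then, for every $w\in L^2(\Omega)$,
\begin{gather}
\n{u}_{L^\infty}+\n{\pa_xu}\lesssim A^{2/3}B^{1/3},\label{A1}\\
\sup_\al\n{(u^2w)_\al}+\n{u^1w}_{H^{-1}}\lesssim A\n{w}.\label{A2}
\end{gather}
\end{lemma}

\begin{proof}
In \eqref{A0}, the maximum principle bounds $\al^2\psi$, the equation then bounds $\psi''$, and interpolation bounds $\al\psi'$.

Let $A_\al=|\al|^{1/2}\n{u_\al}$ and $B_\al=\n{\nabla_\al\om_\al}$. By \eqref{basic}, $\al^2\n{u_\al}\le B_\al$. Hence $|\al|\n{u_\al}\le A_\al^{2/3}B_\al^{1/3}$, which bounds $\pa_xu$. Also by \eqref{basic},
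\[
\n{u_\al}_{L^\infty}\lesssim\n{u_\al}^{1/2}\n{\om_\al}^{1/2}\le\min\big\{|\al|^{-3/8}A_\al^{3/4}B_\al^{1/4},\ |\al|^{-3/2}B_\al\big\}.
\]
Use the first bound for $|\al|\le N$ and the second for $|\al|>N$. H\"older's inequality gives
\[
\n{u}_{L^\infty}\lesssim N^{1/8}A^{3/4}B^{1/4}+N^{-1}B.
\]
The choice $N=(B/A)^{2/3}\ge1$ proves \eqref{A1}.

With $\phi=\Delta^{-1}\om$ we have $\n{u^2_\al}^2_{L^\infty}\le2\al^2\n{\phi_\al}\n{\phi_\al'}\le A_\al^2$. The first part of \eqref{A2} follows by the Cauchy-Schwarz inequality in the convolution. For the second part, let $\vp\in H^1_0(\Omega)$. The embedding $H^{1/2}(\T)\subset L^4(\T)$ and the trace inequality give
\[
\Big|\int_\Omega u^1w\vp\Big|\le\n{u^1}_{L^2_yL^4_x}\n{w}\n{\vp}_{L^\infty_yL^4_x}\lesssim A\n{w}\n{\vp}_{H^1}.\qedhere
\]
\end{proof}

\section{Estimates for the linearized Euler equation}\label{app:E}

\begin{theorem}[{\cite[Theorem 1.2]{IIJ}}]
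Let $U\in\mathrm C$ have the critical point $y_*$. Let $\om^L$ solve
\begin{equation}\label{euler}
\pa_t\om^L+U\pa_x\om^L-U''\pa_x\phi^L=0,\qquad\Delta\phi^L=\om^L,\qquad\phi^L|_{y=\pm1}=0,
\end{equation}
with datum $\om^L(0)\in H^4(\Omega)$ of zero mean in $x$. Then
\begin{gather}
\lra t^2\n{\pa_x\phi^L(t)}+\lra t\n{\pa_y\phi^L(t)}\lesssim\n{\om^L(0)}_{H^4},\label{damp}\\
|\om^L(t,x,y)|\lesssim\big(|y-y_*|^{7/4}+\lra t^{-7/8}\big)\n{\om^L(0)}_{H^4}.\label{dep}
\end{gather}
\end{theorem}

In \cite{IIJ} this is stated on $\T\times[0,1]$, for $C^4$ profiles with one interior non-degenerate critical point and with no discrete or generalized embedded eigenvalues. The spectral condition holds for strictly convex profiles, as noted there after Definition 2.1. The map $(x,y)\mapsto(x/2,(y+1)/2)$ turns our solutions into $\pi$-periodic solutions on that domain. The solution is required to lie in $C_tH^4$, which is the only reason we take $U\in C^6$. In Section \ref{sec:app} the theorem is applied to the real and imaginary parts of the single mode $\om^s_\al e^{i\al x}$, so the right sides become multiples of $\ve_\al$.

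\end{document}
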